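\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newtheorem{contre}[theo]{Counter-example}
\numberwithin{equation}{section}
\renewcommand\thesubsection{\thesection.\Alph{subsection}}

\def\Bb{{\mathbf B}}\def\Db{{\mathbf D}}\def\Eb{{\mathbf E}}\def\Gb{{\mathbf G}}
\def\Lb{{\mathbf L}}\def\Pb{{\mathbf P}}\def\Sb{{\mathbf S}}\def\Tb{{\mathbf T}}
\def\Ub{{\mathbf U}}\def\Vb{{\mathbf V}}\def\Wb{{\mathbf W}}\def\Xb{{\mathbf X}}
\def\Yb{{\mathbf Y}}\def\Zb{{\mathbf Z}}
\def\Gbt{{\tilde{\mathbf G}}}\def\Lbt{{\tilde{\mathbf L}}}
\def\OC{{\mathcal O}}\def\HC{{\mathcal H}}\def\VC{{\mathcal V}}\def\LC{{\mathcal L}}
\def\FM{{\mathbb F}}\def\ZM{{\mathbb Z}}\def\PM{{\mathbb P}}\def\aG{{\mathfrak a}}
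\def\Hrm{{\mathrm H}}\def\RG{{\mathrm R}\Gamma}\def\GG{{\mathrm G}\Gamma}
\def\red{{\mathrm{red}}}\def\sh{{\mathrm{sh}}}\def\opp{{\mathrm{opp}}}
\DeclareMathOperator{\Br}{Br}\DeclareMathOperator{\br}{br}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Ho}{Ho}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\title{The Jordan decomposition of blocks by localization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Bonnaf\'e, Dat and Rouquier that relates the blocks of a finite reductive group to blocks of subgroups attached to isolated elements. Torus actions show that the cohomology bimodule does not depend on the parabolic subgroup, and they determine how the comparison maps compose. This produces the action of the normalizer in all cases, including those in which the original argument is known to be incomplete. Smith theory then turns the Morita equivalence into a splendid Rickard equivalence, with no representation theory of disconnected groups. The assertion about complexes needs a condition on the parabolic subgroup. We find the exact condition, show that it can always be met, and give a Borel subgroup of $\mathbf{SL}_8$ that violates it.
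\end{abstract}

\maketitle

\section{Introduction}

Fix two distinct primes $p$ and $\ell$. Throughout, $\Gb$ is a connected reductive group over $\overline{\FM}_p$ and $F$ is an endomorphism of $\Gb$ having a Frobenius map among its powers. Representations are taken over an $\ell$-modular system $(K,\OC,k)$, where $K$ is a sufficiently large finite extension of $\mathbb Q_\ell$.

A parabolic subgroup $\Pb=\Vb\rtimes\Lb$ with $F(\Lb)=\Lb$ gives rise to the Deligne--Lusztig variety
$$\Yb_\Vb=\Yb^\Gb_\Vb=\{g\Vb\in\Gb/\Vb\mid g^{-1}F(g)\in\Vb\cdot F(\Vb)\},$$
on which $\Gb^F$ acts from the left and $\Lb^F$ from the right. Its cohomology with compact support is computed by Rickard's complex of $\ell$-permutation bimodules $\GG_c(\Yb_\Vb,\OC)$, which is defined up to homotopy.

\subsection{Jordan decomposition}\label{se:intro}
Let $(\Gb^*,F^*)$ be dual to $(\Gb,F)$ and let $s\in\Gb^{*F^*}$ be a semisimple $\ell'$-element. Brou\'e and Michel \cite{BM} attach to it a central idempotent $e_s^{\Gb^F}$ of $\OC\Gb^F$. Take for $\Lb$ an $F$-stable Levi subgroup dual to the smallest Levi subgroup $\Lb^*$ of $\Gb^*$ that contains $C^\circ_{\Gb^*}(s)$. Put $e=e_s^{\Lb^F}$ and let $N$ be the stabilizer of $e$ in $N_{\Gb^F}(\Lb)$.

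When $C_{\Gb^*}(s)\subset\Lb^*$, the cohomology of $\Yb_\Vb$ gives a Morita equivalence between $\OC\Gb^Fe_s^{\Gb^F}$ and $\OC\Lb^Fe$. This was predicted by Brou\'e \cite{Bro} and established by Bonnaf\'e and Rouquier \cite{BR}. The main theorem of Bonnaf\'e, Dat and Rouquier \cite[Theorem 1.1]{BDR} removes the hypothesis on $C_{\Gb^*}(s)$, with $N$ in place of $\Lb^F$, and lifts the equivalence to the homotopy category. Our purpose is to give a simpler proof of that theorem.

Let $\br_Q$ denote the Brauer morphism and $\Delta Q$ the diagonal copy of $Q$. We call $\Pb$ \emph{balanced} if
$$\dim\Yb_\Vb^{\Delta Q}=\dim\Yb_\Vb^{\Delta(nQn^{-1})}$$
for all $n\in N$ and all $\ell$-subgroups $Q$ of $\Lb^F$ such that $\br_Q(e)\neq0$. If $N=\Lb^F$, every $\Pb$ is balanced.

\begin{theo}\label{th:main}
\leavevmode
\begin{itemize}
\item[(a)] Up to isomorphism, the $(\OC\Gb^F,\OC\Lb^F)$-bimodule $\Hrm_c^{\dim\Yb_\Vb}(\Yb_\Vb,\OC)e$ does not depend on $\Pb$. It extends to an $(\OC\Gb^F,\OC N)$-bimodule $M$ that induces a Morita equivalence between $\OC\Gb^Fe_s^{\Gb^F}$ and $\OC Ne$.
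\item[(b)] There are balanced parabolic subgroups with Levi complement $\Lb$. For each of them, $\GG_c(\Yb_\Vb,\OC)^\red e$ extends to a complex $C$ of $(\OC\Gb^F,\OC N)$-bimodules with cohomology $M$, and $C$ induces a splendid Rickard equivalence between $\OC\Gb^Fe_s^{\Gb^F}$ and $\OC Ne$.
\item[(c)] Two blocks that correspond under $M$ have a common defect group and, for suitable maximal subpairs, the same fusion system on it.
\item[(d)] If $\Pb$ is not balanced, the action of $\Lb^F$ on $\GG_c(\Yb_\Vb,\OC)e$ does not extend to $N$, even after replacing this complex of bimodules by a homotopy equivalent one.
\end{itemize}
\end{theo}

Two points need comment. First, the construction of the action of $N$ in \cite{BDR} relies on \cite[Proposition 7.3]{BDR}, whose proof is incomplete. This is reported by Ruhstorfer \cite{Ru}, who obtains the action when $N/\Lb^F$ is cyclic, and when $\Gb$ is simple, defined over $\FM_q$, and $\ell\nmid q^2-1$. We know of no earlier proof of (a) without restrictions.

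Second, no condition on $\Pb$ appears in \cite{BDR}. But parabolic subgroups that are not balanced exist (Counter-example \ref{ex:sl8}), so by (d) the assertion of \cite{BDR} about complexes is false for some choices of $\Pb$. Part (b) proves it for every $\Pb$ for which it is true. The existence of the two equivalences and the preservation of the local structure hold with no condition.

The deep results that we use are the three theorems of \cite{BR} recalled in Theorem \ref{th:BR}, on which \cite{BDR} also rests. No result of \cite{BDR} is used. A different route to a Jordan decomposition of derived categories, through categorical traces and for $\ell$ not a torsion prime of $\Gb^*$, is due to Eteve \cite{Et}.

\subsection{Changing the parabolic subgroup}
The maps $\Theta$ that compare the cohomology for two parabolic subgroups were introduced in \cite[\S6.A]{BDR}, and we keep their definition. They are shown there to be invertible by a reduction to Borel subgroups, followed by an induction on lengths and a computation in $\mathbf{SL}_2$. We keep the reduction and replace the rest by one torus action, in the manner of Deligne and Lusztig \cite[\S6]{DL}. Localization at the fixed points of a second torus action shows that the maps $\Theta$ compose up to an explicit sign. A binomial identity removes the sign, and $N$ acts. For tori and in characteristic zero, these maps were studied by Kaletha \cite[\S2.5]{Ka}. A $3$-cocycle of the same nature as our sign appears in the work of Lusztig and Yun \cite{LY}.

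\subsection{Local methods}
To reach the homotopy category, one has to know that the relevant part of the cohomology of each $\Yb_\Vb^{\Delta Q}$ lies in one degree. For this, \cite[\S\S3--4]{BDR} extends rational series and the theorem of Brou\'e and Michel to disconnected groups, and computes the coroots of fixed point subgroups. We do not identify $\br_Q(e)$ at all. Smith theory carries the two facts that we need from the variety to its fixed points.

\subsection{Structure of the article}
Section \ref{se:notations} fixes notation and states the results that we quote. The action of $N$ is built in \S\ref{se:comparing}. Fixed points of $\ell$-subgroups are the subject of \S\ref{se:fixed}. Theorem \ref{th:main} is proved in \S\ref{se:jordan}, with the help of three facts on $\ell$-permutation modules that are proved in the appendix.

\section{Notations}\label{se:notations}

\subsection{Modules}
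The letter $\Lambda$ stands for $K$, $\OC$ or $k$. Modules are finitely generated and complexes are bounded. We write $X^\red$ for the complex obtained from $X$ by deleting its contractible direct summands. Its isomorphism class depends only on the homotopy class of $X$. Given finite groups $G$ and $H$, a $(G,H)$-bimodule or variety is acted on by $G\times H$ through $(g,h)x=gxh^{-1}$.

An \emph{$\ell$-permutation} $\OC G$-module is a direct summand of a sum of modules $\OC[G/R]$, where the $R$ are $\ell$-subgroups. For an $\ell$-subgroup $R$, the Brauer functor is
$$\Br_R(U)=k\otimes_\OC\Bigl(U^R\big/\sum_{R'\subsetneq R}\Tr_{R'}^RU^{R'}\Bigr).$$
It sends $\OC[\Omega]$ to $k[\Omega^R]$, and on $\ell$-permutation modules it commutes with duals and with $\otimes_\OC$. We have $\Br_R(bU)=\br_R(b)\Br_R(U)$ for a central idempotent $b$. If $H\subset G$, a complex $X=X^\red$ of $\ell$-permutation $\OC(G\times H)$-modules is \emph{splendid} if the indecomposable summands of its terms have a vertex in $\Delta H$. It induces a \emph{Rickard equivalence} between $\OC Gb$ and $\OC Hc$ if $X=bXc$ and the canonical maps $\OC Hc\to X^*\otimes_{\OC G}X$ and $\OC Gb\to X\otimes_{\OC H}X^*$ are homotopy equivalences of complexes of bimodules.

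\subsection{Varieties}\label{se:varieties}
Varieties are quasi-projective over $\overline\FM_p$, and Tate twists are trivialized once and for all. An \emph{affine fibration} is a smooth surjective map $\Xb'\to\Xb$ whose fibres are affine spaces of a fixed dimension $m$. Integration along the fibres is then an isomorphism $\Hrm_c^{i+2m}(\Xb',\Lambda)\to\Hrm_c^i(\Xb,\Lambda)$, compatible with composition and with base change. A connected group acting on $\Xb$ acts trivially on $\Hrm^*_c(\Xb,\Lambda)$ \cite[6.4, 6.5]{DL}.

Let a finite group $G$ act on $\Xb$. By \cite[Theorems 3.2 and 4.2]{Ri1}, the terms of $\GG_c(\Xb,\OC)^\red$ are summands of sums of permutation modules on orbits of points of $\Xb$, and for every $\ell$-subgroup $R$ there is an $N_G(R)$-equivariant homotopy equivalence
\begin{equation}\label{eq:rickard}
\Br_R\GG_c(\Xb,\OC)\simeq\GG_c(\Xb^R,k).
\end{equation}

\subsection{Reductive groups}\label{se:reductive}
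Until the end of \S\ref{se:fixed}, $\Lb$ is any $F$-stable Levi subgroup of $\Gb$. Let $\VC$ be the set of unipotent radicals of the parabolic subgroups with Levi complement $\Lb$, and let $\Vb^-$ be the opposite of $\Vb\in\VC$. For $\Vb_1,\Vb_2,\Vb_3\in\VC$, the set $\Vb_1\Vb_2$ is closed and is isomorphic to $(\Vb_1\cap\Vb_2^-)\times\Vb_2$ by multiplication. Hence
\begin{equation}\label{eq:triple}
\Vb_1\Vb_2\cap\Vb_3\Vb_2=(\Vb_1\cap\Vb_2^-\cap\Vb_3)\Vb_2.
\end{equation}

Put $\Zb=Z(\Lb)^\circ$ and $\aG=X_*(\Zb)\otimes\mathbb R$. The roots of $\Gb$ that are not roots of $\Lb$ define a set $\HC$ of hyperplanes of $\aG$, and $\VC$ is identified with the set of chambers. The actions of $F$ and of $N_{\Gb^F}(\Lb)$ on $\aG$, $\HC$ and $\VC$ commute.

For $H\in\HC$, let $\Vb_H\subset\Vb$ be the product of the root subgroups for the roots that vanish on $H$. For an $\ell$-subgroup $Q$ of $\Lb^F$, put
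$$m_Q(H)=\dim\Vb_H^Q,\qquad m(H)=\dim\Vb_H,\qquad q(H)=\deg\bigl(F:\Vb_H\to F(\Vb_H)\bigr).$$
Dimensions of fixed points can be read on Lie algebras, and the two possible groups $\Vb_H$ have opposite roots. So these numbers do not depend on $\Vb$. For $n\in N_{\Gb^F}(\Lb)$ we have
\begin{equation}\label{eq:invariance}
m_Q(FH)=m_Q(H)=m_{nQn^{-1}}(nH),\qquad q(nH)=q(H).
\end{equation}
If $\Wb$ is an intersection of members of $\VC$, then $\Wb^Q$ is connected, because a cocharacter of $\Zb$ contracts it to $1$. Moreover $\Wb$ is an increasing union of $\Lb^F$-stable finite $p$-groups, so $\Hrm^1(R,\Wb)$ is trivial for any $\ell$-group $R$ acting through $\Lb^F$.

We fix a regular embedding $\Gb\subset\Gbt=\Gb\cdot Z(\Gbt)$, with $Z(\Gbt)$ connected, and put $\Lbt=\Lb\cdot Z(\Gbt)$. We take $K$ large enough to contain $\sqrt p$ and the roots of unity of order $2|\Gbt^F|$. The dual map $\Gbt^*\to\Gb^*$ is onto, also on rational points, and its kernel is a central torus. If a semisimple element $\tilde t$ maps to $t$, then $C_{\Gbt^*}(\tilde t)$ is connected and maps onto $C^\circ_{\Gb^*}(t)$. By \cite[Proposition 11.7]{Bon2}, we have
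\begin{equation}\label{eq:tilde}
e_t^{\Gb^F}=\sum_{\tilde t}e_{\tilde t}^{\Gbt^F},
\end{equation}
where $\tilde t$ runs over the classes of semisimple $\ell'$-elements of $\Gbt^{*F^*}$ above the class of $t$. The same holds for $\Lb\subset\Lbt$.

\subsection{Deligne--Lusztig varieties}

\begin{theo}[Bonnaf\'e--Rouquier]\label{th:BR}
Let $t\in\Lb^{*F^*}$ be a semisimple $\ell'$-element and let $\Vb\in\VC$.
\begin{itemize}
\item[(a)] The module $k\Lb^Fe_t^{\Lb^F}$ lies in the thick subcategory of $D^b(k\Lb^F)$ generated by the complexes $\RG_c(\Yb^\Lb_\Ub,k)e_\theta$. Here $\Ub\rtimes\Tb$ is a Borel subgroup of $\Lb$ with $F(\Tb)=\Tb$, the pair $(\Tb,\theta)$ is dual to a pair $(\Tb^*,t)$, and $e_\theta$ is the block of $k\Tb^F$ containing $\theta$.
\item[(b)] If $C^\circ_{\Gb^*}(t)\subset\Lb^*$, the canonical map $\Hrm^*_c(\Yb_\Vb,k)e_t^{\Lb^F}\to\Hrm^*(\Yb_\Vb,k)e_t^{\Lb^F}$ is bijective, and both sides are concentrated in degree $\dim\Yb_\Vb$. In particular, $\Hrm^*_c(\Yb_\Vb,\OC)e_t^{\Lb^F}$ is free over $\OC$ and concentrated in that degree.
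\item[(c)] If $C_{\Gb^*}(t)\subset\Lb^*$, this bimodule induces a Morita equivalence between $\OC\Gb^Fe_t^{\Gb^F}$ and $\OC\Lb^Fe_t^{\Lb^F}$.
\end{itemize}
\end{theo}

These are Theorems A$'$, 11.7 and B$'$ of \cite{BR}. The bijection in (b) is obtained by taking global sections in the isomorphism $j_!\mathcal F\simeq\mathrm Rj_*\mathcal F$ proved there, where $j$ is a compactification of $\Yb_\Vb/\Lb^F$ and $\mathcal F$ is the local system attached to $k\Lb^Fe_t^{\Lb^F}$.

We call an idempotent of $\OC\Lb^F$ \emph{regular} if it is a sum of idempotents $e_t^{\Lb^F}$ with $C^\circ_{\Gb^*}(t)\subset\Lb^*$. By \eqref{eq:tilde}, it is then regular for $\Lbt\subset\Gbt$ as well.

\section{Comparing parabolic subgroups}\label{se:comparing}

In this section $e$ is a regular idempotent. We construct the comparison maps, compute their composition, and deduce an action of the normalizer.

\subsection{Setting}\label{se:setting}
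The following definitions are those of \cite[\S6.A]{BDR}. Given a sequence $\Vb_\bullet=(\Vb_1,\dots,\Vb_r)$ in $\VC$, put $\Vb_{i+r}=F(\Vb_i)$, $\Pb_i=\Lb\Vb_i$ and
$$\Yb(\Vb_\bullet)=\Bigl\{(g_i\Vb_i)\in\prod_{i=1}^r\Gb/\Vb_i\ \Bigm|\ g_i^{-1}g_{i+1}\in\Vb_i\Vb_{i+1}\text{ for }1\le i\le r\Bigr\},$$
where $g_{r+1}=F(g_1)$. The groups $\Gb^F$ and $\Lb^F$ act diagonally, the second one freely. We put $M(\Vb_\bullet)=\Hrm^*_c(\Yb(\Vb_\bullet),\OC)e$. Two kinds of maps relate these bimodules.

The \emph{shift} $\sh:\Yb(\Vb_1,\dots,\Vb_r)\to\Yb(\Vb_2,\dots,\Vb_{r+1})$ sends $(g_i\Vb_i)_{1\le i\le r}$ to $(g_i\Vb_i)_{2\le i\le r+1}$. Like $F$, it is a universal homeomorphism, so $\sh^*$ is an isomorphism.

For $2\le j\le r$, let $\Yb_j\subset\Yb(\Vb_\bullet)$ be the closed subvariety where $g_{j-1}^{-1}g_{j+1}\in\Vb_{j-1}\Vb_{j+1}$. At a point of $\Yb_j$ we may choose $g_{j-1}=g_{j+1}=g$, and by \eqref{eq:triple} the possible $j$-th components are the $gv\Vb_j$ with $v\in\Vb_{j-1}\cap\Vb_j^-\cap\Vb_{j+1}$. So forgetting that component is an affine fibration, obtained by base change from $\Gb/(\Vb_{j-1}\cap\Vb_j\cap\Vb_{j+1})\to\Gb/(\Vb_{j-1}\cap\Vb_{j+1})$. Restriction to $\Yb_j$ followed by integration defines the \emph{contraction}
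$$\psi_j:M(\Vb_1,\dots,\Vb_r)\longrightarrow M(\Vb_1,\dots,\Vb_{j-1},\Vb_{j+1},\dots,\Vb_r).$$
Base change gives
\begin{equation}\label{eq:shift}
\psi_j\circ\sh^*=\sh^*\circ\psi_{j-1}\qquad(3\le j\le r).
\end{equation}

\subsection{Vanishing}

\begin{lem}\label{le:vanishing}
Let $2\le j\le r+1$ and let $\Db\neq\Pb_1\Pb_j$ be a $(\Pb_1,\Pb_j)$-double coset. Let $\Yb_\Db\subset\Yb(\Vb_\bullet)$ be the subvariety where $g_1^{-1}g_j\in\Db$. Then $\Hrm_c^*(\Yb_\Db,\Lambda)e=0$.
\end{lem}

\begin{proof}
We may take $\Lambda=k$. The variety $\Yb_\Db$ is open, closed and $\Lb^F$-stable in its analogue for $\Gbt$. So we may assume that $Z(\Gb)$ is connected, and that $e=e_t^{\Lb^F}$ with $C_{\Gb^*}(t)\subset\Lb^*$. By Theorem \ref{th:BR}(a) and the K\"unneth formula, it suffices to show that $\Hrm_c^*(\Yb_\Db\times_{\Lb^F}\Yb_\Ub^\Lb,k)e_\theta=0$ for $\Ub$, $\Tb$ and $\theta$ as in that statement.

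Put $\Ub_i=\Ub\Vb_i$ for $i\le r$, $\Ub_{r+1}=F(\Ub_1)$ and $\Bb_i=\Tb\Ub_i$. As in the transitivity of Deligne--Lusztig induction \cite[11.5]{DM}, Lang's theorem in $\Lb$ gives an isomorphism
$$\Yb(\Vb_\bullet)\times_{\Lb^F}\Yb^\Lb_\Ub\xrightarrow{\ \sim\ }\Yb(\Ub_\bullet),\qquad\bigl((g_i\Vb_i),l\Ub\bigr)\mapsto(g_il\Ub_i).$$
The image of $\Yb_\Db\times_{\Lb^F}\Yb_\Ub^\Lb$ is a union of strata $\Yb_w=\{g_1^{-1}g_j\in\Bb_1w\Bb_j\}$, where $w\in N_\Gb(\Tb)/\Tb$ is not in the Weyl group of $\Lb$. Fix such a $w$ and put
$$\Xb_w=\{(x,(g_i\Ub_i))\in\Gb\times\Yb_w\mid x\Ub_1=g_1\Ub_1,\ x^{-1}g_j\in w\Bb_j\}.$$
This is a torsor over $\Yb_w$ under $\Ub_1\cap{}^w\Ub_j$, so it is enough to prove that $\Hrm_c^*(\Xb_w,k)e_\theta=0$.

Consider the group $\Sb=\{(a,b)\in\Tb\times\Tb\mid a^{-1}F(a)=b\cdot w^{-1}(b)^{-1}\}$. We let $(a,b)$ send $x$ to $xa$, and $g_i\Ub_i$ to
$$xb^{-1}x^{-1}\,g_i\,ab\,\Ub_i\quad\text{if }1\le i\le j,\qquad\qquad g_iF(a)\Ub_i\quad\text{if }j\le i\le r+1.$$
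Each formula preserves the relations between consecutive terms. They agree for $i=j$: write $g_j\Ub_j=xn\Ub_j$ with $n$ a representative of $w$, and note that $b^{-1}nab=nF(a)$. Finally $g_1\Ub_1$ goes to $g_1a\Ub_1$, which is compatible with $g_{r+1}=F(g_1)$. We have therefore defined an action of $\Sb$ on $\Xb_w$, and $\Tb^F\times1$ lifts the action of $\Tb^F$ on $\Yb_w$.

Suppose that $\Hrm_c^*(\Xb_w,k)e_\theta\neq0$. Then $\theta$ is trivial on $(\Tb^F\times1)\cap\Sb^\circ$. Choose $d\geq 1$ such that $F^d$ acts on $\Tb$ as a power map $a\mapsto a^{q_0}$. Let $\zeta$ generate $\FM_{q_0}^\times$ and put $\nu=1+F+\dots+F^{d-1}$. Let $\lambda\in X_*(\Tb)$ and $\mu=\lambda-w^{-1}\lambda$. The cocharacter $(\nu\mu,(q_0-1)\lambda)$ takes its values in $\Sb^\circ$, and its value at $\zeta$ is $(\nu\mu(\zeta),1)$. Hence the character $\lambda\mapsto\theta(\nu\lambda(\zeta))$ of $X_*(\Tb)=X^*(\Tb^*)$ is fixed by $w$. By the definition of duality, this character is evaluation at $t$. So $w$ centralizes $t$ and belongs to the Weyl group of $\Lb$, a contradiction.
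\end{proof}

\begin{coro}\label{co:contraction}
We have $\Hrm_c^*(\Yb(\Vb_\bullet)\setminus\Yb_2,\Lambda)e=0$ for $r\ge2$. All contractions are isomorphisms, and each $M(\Vb_\bullet)$ is free over $\OC$ and concentrated in one degree.
\end{coro}

\begin{proof}
Suppose that $v\in\Vb_2$ lies in $\Vb_1l\Vb_3$ with $l\in\Lb$. This double coset is stable under conjugation by $\Zb$, and it is closed, being an orbit of a unipotent group. Contracting $v$ to $1$, we see that it is $\Vb_1\Vb_3$. Thus $\Vb_1\Vb_2\Vb_3\cap\Pb_1\Pb_3=\Vb_1\Vb_3$. The complement of $\Yb_2$ is therefore the union of the varieties $\Yb_\Db$ of Lemma \ref{le:vanishing} for $j=3$. This gives the first assertion and shows that $\psi_2$ is bijective. The rest follows from \eqref{eq:shift} and Theorem \ref{th:BR}(b).
\end{proof}

For $\Vb,\Vb'\in\VC$ we obtain an isomorphism of bimodules
$$\Theta^0_{\Vb,\Vb'}:M(\Vb')\xrightarrow{\psi_2^{-1}}M(\Vb',F(\Vb))\xrightarrow{\sh^*}M(\Vb,\Vb')\xrightarrow{\psi_2}M(\Vb).$$
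We put $\Theta_{\Vb,\Vb'}=\prod_Hq(H)^{-1/2}\cdot\Theta^0_{\Vb,\Vb'}$, where $H$ runs over the hyperplanes that separate $\Vb$ from $\Vb'$ and the square roots are powers of a fixed $\sqrt p\in\OC^\times$. Note that $\Theta_{\Vb,\Vb}$ is the identity.

\subsection{Transitivity}
For four members of $\VC$, put
$$\sigma(\Vb_1,\Vb_2,\Vb_3,\Vb_4)=\dim(\Vb_1\cap\Vb_2^-\cap\Vb_3\cap\Vb_4^-).$$
This is the sum of the $m(H)$ over the hyperplanes that separate each of the three consecutive pairs.

\begin{lem}\label{le:sign}
Let $r=3$. The maps $\psi_2\psi_2$ and $\psi_2\psi_3$ from $M(\Vb_1,\Vb_2,\Vb_3)$ to $M(\Vb_1)$ differ by the factor $(-1)^{\sigma(\Vb_1,\Vb_2,\Vb_3,\Vb_4)}$.
\end{lem}

\begin{proof}
The modules are free, so we may use coefficients in $K$. Let $\Yb'$ be the part of $\Yb(\Vb_\bullet)$ where $g_1^{-1}g_4\in\Pb_1\Pb_4$. It is closed in an open union of strata. So Lemma \ref{le:vanishing} identifies $K\otimes M(\Vb_\bullet)$ with $\Hrm_c^*(\Yb')e$, compatibly with restriction to closed subvarieties of $\Yb(\Vb_\bullet)$ contained in $\Yb'$. Put
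\begin{align*}
\Xb&=\{(x,(g_i\Vb_i))\in\Gb\times\Yb'\mid x\Vb_1=g_1\Vb_1,\ x^{-1}g_4\in\Pb_4\},\\
\Xb_0&=\{x\in\Gb\mid x^{-1}F(x)\in\Vb_4\}.
\end{align*}
These are torsors under $\Vb_1\cap\Vb_4$ over $\Yb'$ and over $\Yb_{\Vb_1}$. So we may regard our two maps as going from $\Hrm^*_c(\Xb)e$ to $\Hrm_c^*(\Xb_0)e$, and each of these spaces is concentrated in one degree.

By the description of the fibres in \S\ref{se:setting}, $\psi_2\psi_2$ is restriction to a closed subvariety $\Xb_0\times\Eb$ of $\Xb$, followed by integration over $\Eb$. The same is true of $\psi_2\psi_3$, with $\Xb_0\times\Eb'$. Explicitly, for a point $(x,u,v)$ of one of these products,
\begin{align*}
\Eb&=(\Vb_1\cap\Vb_3^-\cap\Vb_4)\times(\Vb_1\cap\Vb_2^-\cap\Vb_3),&(g_1,g_2,g_3)&=(x,xuv,xu),\\
\Eb'&=(\Vb_1\cap\Vb_2^-\cap\Vb_4)\times(\Vb_2\cap\Vb_3^-\cap\Vb_4),&(g_1,g_2,g_3)&=(x,xu,xuv).
\end{align*}

Let $z\in\Zb$ fix $x$ and send $g_i\Vb_i$ to $xzx^{-1}g_iz^{-1}\Vb_i$. This fixes $g_1\Vb_1$ and $g_4\Vb_4$, so it defines an action on $\Xb$, which commutes with $\Gb^F\times\Lb^F$. On $\Eb$ and $\Eb'$ it is conjugation, and it is linear in root coordinates. Give a root the sign $+$ or $-$ in position $i$ according as it occurs in $\Vb_i$ or in $\Vb_i^-$. The weights of both $\Eb$ and $\Eb'$ include the roots of types $({+}{+}{-}{+})$, $({+}{-}{-}{+})$ and $({+}{-}{+}{+})$. The remaining weights are the roots of type $({+}{-}{+}{-})$ for $\Eb$, and their negatives for $\Eb'$. Restrict the action to a cocharacter $\mathbb G_m\to\Zb$ lying on no hyperplane. The products $\wt(\Eb)$ and $\wt(\Eb')$ of the weights are then non-zero integers, and their ratio is $(-1)^{\sigma(\Vb_1,\dots,\Vb_4)}$.

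It remains to prove the localization formula
\begin{equation}\label{eq:localization}
\wt(\Eb)\int_\Eb\xi=\wt(\Eb')\int_{\Eb'}\xi\qquad\text{for }\xi\in\Hrm_c^*(\Xb)e.
\end{equation}
Let $m=\dim\Eb=\dim\Eb'$. Write $\hat\Xb=\Xb\times^{\mathbb G_m}(\mathbb A^{m+1}\setminus0)$, and define $\hat\Eb$ in the same way. The $e$-part of the Leray spectral sequence of $\hat\Xb\to\PM^m$ has a single row, so $\xi$ is the restriction to a fibre of a class $\hat\xi\in\Hrm^*_c(\hat\Xb)e$ of the same degree. Since $\Hrm_c^*(\Xb_0)e$ lies in one degree, the K\"unneth formula shows that $\hat\xi$ restricts on $\Xb_0\times\hat\Eb$ to $(\int_\Eb\xi)\otimes\tau$. Here $\tau$ is the class of the zero section of the vector bundle $\hat\Eb\to\PM^m$, which spans $\Hrm_c^{2m}(\hat\Eb)$. Hence $\hat\xi$ restricts on $\Xb_0\times\PM^m$ to
$$\Bigl(\int_\Eb\xi\Bigr)\otimes c_m(\hat\Eb)=\wt(\Eb)\Bigl(\int_\Eb\xi\Bigr)\otimes h^m,$$
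where $h$ is the Chern class of the line bundle of weight one. The same subvariety $\Xb_0\times\PM^m$ is the zero section for $\Eb'$, and $h^m\neq0$. This proves \eqref{eq:localization}.
\end{proof}

The next result answers, for regular idempotents, the question on transitivity raised in \cite[\S6.A]{BDR}.

\begin{prop}\label{pr:composition}
Let $\Vb_1,\Vb_2,\Vb_3\in\VC$. Put $\Vb_{i+3}=F(\Vb_i)$ and $\sigma_i=\sigma(\Vb_i,\dots,\Vb_{i+3})$. Then
$$\Theta_{\Vb_1,\Vb_2}\Theta_{\Vb_2,\Vb_3}=(-1)^{\sigma_1+\sigma_2+\sigma_3}\,\Theta_{\Vb_1,\Vb_3}.$$
\end{prop}

\begin{proof}
Let $\xi_3\in M(\Vb_3,\Vb_4,\Vb_5)$, $\xi_2=\sh^*\xi_3$ and $\xi_1=\sh^*\xi_2$. Put $x_i=\psi_2\psi_2\xi_i$ and $x'_i=\psi_2\psi_3\xi_i$. These belong to $M(\Vb_i)$, and $x'_i=(-1)^{\sigma_i}x_i$ by Lemma \ref{le:sign}. We have
$$\psi_3\xi_2=\sh^*\psi_2\xi_3,\qquad\psi_3\xi_1=\sh^*\psi_2\xi_2,\qquad\psi_2\xi_1=\delta\cdot\sh^*\psi_3\xi_3,$$
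where $\delta$ is the degree of $F$ on $\Vb_1\cap\Vb_2^-\cap\Vb_3$. The first two equalities are cases of \eqref{eq:shift}. For the third, note that $\sh^2$ maps the fibration defining $\psi_2$ to the one defining $\psi_3$, by $\sh$ on the base and by $F$ on the fibres. Applying $\psi_2$, we get
$$\Theta^0_{\Vb_2,\Vb_3}x_3=x'_2,\qquad\Theta^0_{\Vb_1,\Vb_2}x_2=x'_1,\qquad\delta\,\Theta^0_{\Vb_1,\Vb_3}x'_3=x_1.$$
As $x_3$ is arbitrary, the formula holds for $\Theta^0$ with an extra factor $\delta$ on the right. Now $\delta$ is the product of the $q(H)$ over the hyperplanes that separate $\Vb_2$ from both $\Vb_1$ and $\Vb_3$, and the normalization of $\Theta$ cancels it.
\end{proof}

\subsection{Action of the normalizer}

\begin{theo}\label{th:action}
Let $\Lb^F\subset N\subset N_{\Gb^F}(\Lb)$ be a group fixing $e$, with $A=N/\Lb^F$ abelian. For every $\Vb\in\VC$, the bimodule $M(\Vb)$ extends to an $(\OC\Gb^F,\OC N)$-bimodule.
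\end{theo}

\begin{proof}
$\bullet$ \emph{Step 1: removing the signs.} Choose a surjection $\Gamma_0\to A$ with $\Gamma_0$ free abelian of finite rank. The free abelian group $\Gamma=\Gamma_0\times F^\ZM$ acts on $\VC$ and $\HC$. Let $x_H(\gamma,\gamma')\in\FM_2$ be $1$ if $H$ separates $\gamma\Vb$ from $\gamma'\Vb$, and $0$ otherwise. Then $x=(x_H)$ is a homogeneous $1$-cocycle of $\Gamma$ with values in $\FM_2^\HC$. By Shapiro's lemma, the map $\Hrm^1(\Gamma,\ZM^\HC)\to\Hrm^1(\Gamma,\FM_2^\HC)$ is a product of maps $\Hom(\Gamma_H,\ZM)\to\Hom(\Gamma_H,\FM_2)$. These are onto, since the stabilizers $\Gamma_H$ are free abelian. Coboundaries lift as well, so $x$ lifts to a homogeneous cocycle $y$ with values in $\ZM^\HC$. Put
$$\eta(\gamma_1,\gamma_2,\gamma_3)=\sum_{H\in\HC}m(H)\binom{y_H(\gamma_1,\gamma_2)}{2}\,y_H(\gamma_2,\gamma_3).$$
This function is $\Gamma$-invariant. We abbreviate its value as $\eta_{123}$. The identity $\binom{u+v}2=\binom u2+\binom v2+uv$ gives, modulo $2$,
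$$\eta_{234}+\eta_{134}+\eta_{124}+\eta_{123}\equiv\sum_Hm(H)\,y_H(\gamma_1,\gamma_2)\,y_H(\gamma_2,\gamma_3)\,y_H(\gamma_3,\gamma_4)\equiv\sigma(\gamma_1\Vb,\dots,\gamma_4\Vb).$$
Now let $\gamma_{i+3}=F\gamma_i$ and apply Proposition \ref{pr:composition} to $\Vb_i=\gamma_i\Vb$. Since $\eta_{456}=\eta_{123}$, we find
$$\sigma_1+\sigma_2+\sigma_3\equiv(\eta_{124}+\eta_{245})+(\eta_{235}+\eta_{356})+(\eta_{134}+\eta_{346}).$$
Therefore the maps
$$T_{\gamma,\gamma'}=(-1)^{\eta(\gamma,\gamma',F\gamma)+\eta(\gamma',F\gamma,F\gamma')}\,\Theta_{\gamma\Vb,\gamma'\Vb}$$
satisfy $T_{\gamma_1,\gamma_2}T_{\gamma_2,\gamma_3}=T_{\gamma_1,\gamma_3}$. In particular $T_{1,1}$ is the identity.

\smallskip
$\bullet$ \emph{Step 2: the action.} Right multiplication by $n\in N$ is an isomorphism from $\Yb({}^n\Vb_\bullet)$ to $\Yb(\Vb_\bullet)$. We write $\xi\mapsto\xi n$ for the induced map $M({}^n\Vb_\bullet)\to M(\Vb_\bullet)$. It commutes with shifts and contractions. For $(n,\gamma)\in N\times_A\Gamma_0$, the invariance of $\eta$ and \eqref{eq:invariance} give $T_{\gamma',1}(\xi n)=T_{\gamma\gamma',\gamma}(\xi)n$. Hence
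\begin{equation}\label{eq:action}
\xi*(n,\gamma)=T_{\gamma,1}(\xi)\,n
\end{equation}
is a right action of $N\times_A\Gamma_0$ on $M(\Vb)$. It commutes with $\Gb^F$ and extends the action of $\Lb^F\times1$. The kernel of $\Gamma_0\to A$ acts by a character with values in $\{\pm1\}$. Extend it to a character $\chi$ of $\Gamma_0$, with values in the roots of unity of order dividing $2|A|$. After multiplication by $\chi(\gamma)^{-1}$, the action \eqref{eq:action} factors through $N$.
\end{proof}

\section{Fixed points of $\ell$-subgroups}\label{se:fixed}

In this section $e$ is again a regular idempotent. We show that each Brauer quotient of $\GG_c(\Yb_\Vb,\OC)e$ has its cohomology in one degree, and we study that degree.

\subsection{Smith theory}
The following lemma is the classical localization argument (see \cite{Qu,Tr}), with an idempotent inserted.

\begin{lem}\label{le:smith}
Let a finite group $G$ act on a variety $\Xb$. Let $b$ be a central idempotent of $kG$ and $R$ an $\ell$-subgroup of $G$.
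\begin{itemize}
\item[(a)] If $b\Hrm_c^*(\Xb,k)=0$, then $\br_R(b)\Hrm^*_c(\Xb^R,k)=0$.
\item[(b)] If $b\Hrm_c^*(\Xb,k)\to b\Hrm^*(\Xb,k)$ is bijective, so is $\br_R(b)\Hrm_c^*(\Xb^R,k)\to\br_R(b)\Hrm^*(\Xb^R,k)$.
\end{itemize}
\end{lem}

\begin{proof}
We argue by induction on $|R|$. Let $R'$ be a normal subgroup of index $\ell$ in $R$, and put $S=R/R'$ and $\Xb'=\Xb^{R'}$. Restriction gives a $C_G(R)$-equivariant isomorphism in Tate cohomology
$$\hat\Hrm^*(S,\RG_c(\Xb',k))\xrightarrow{\ \sim\ }\hat\Hrm^*(S,\RG_c(\Xb^R,k))=\hat\Hrm^*(S,k)\otimes\Hrm^*_c(\Xb^R,k),$$
and the same is true without supports. Indeed, the relative $S$-equivariant cohomology is the cohomology of $\Xb'/S$ with coefficients in the extension by zero of $k$ from the free locus. It vanishes in large degrees, and Tate cohomology is periodic.

The group $S$ permutes $C_G(R')\setminus C_G(R)$ freely, so $\br_{R'}(b)-\br_R(b)$ is a trace $\Tr_1^S(c)$ with $c\in kC_G(R')$. The action of a trace factors through an induced complex, so it is zero on Tate cohomology. Thus
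$$\hat\Hrm^*\bigl(S,\br_{R'}(b)\RG_c(\Xb',k)\bigr)\simeq\hat\Hrm^*(S,k)\otimes\br_R(b)\Hrm_c^*(\Xb^R,k).$$
The same holds without supports, compatibly with the canonical maps $\RG_c\to\RG$. Since $\hat\Hrm^*(S,k)\ne0$, both assertions pass from $R'$ to $R$.
\end{proof}

\subsection{Local cohomology}
The first lemma and its argument are taken from \cite[\S3.A]{BDR}. We write $\LC(g)=g^{-1}F(g)$.

\begin{lem}\label{le:diagonal}
An $\ell$-subgroup $R$ of $\Gb^F\times\Lb^F$ with a fixed point in $\Yb_\Vb$ is conjugate to $\Delta Q$, where $Q$ is its image in $\Lb^F$. Consequently $\GG_c(\Yb_\Vb,\OC)^\red$ is splendid.
\end{lem}

\begin{proof}
Let $g\Vb$ be fixed. Then $(a,l)\mapsto g^{-1}agl^{-1}$ is a cocycle of $R$ with values in $\Vb$. As $\Hrm^1(R,\Vb)$ is trivial, we may choose $g$ in its coset so that $a=glg^{-1}$ for all $(a,l)\in R$. Then $\LC(g)$ lies in $(\Vb\cdot F(\Vb))^Q$, which is connected, and hence in $C_\Gb^\circ(Q)$. Lang's theorem gives $g\in\Gb^FC^\circ_\Gb(Q)$, which proves the first assertion. The second follows from \S\ref{se:varieties}.
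\end{proof}

For an $\ell$-subgroup $Q$ of $\Lb^F$, let $d_Q(\Vb)$ be the sum of the $m_Q(H)$ over the hyperplanes that separate $\Vb$ from $F(\Vb)$.

\begin{prop}\label{pr:local}
The variety $\Yb_\Vb^{\Delta Q}$ is smooth of pure dimension $d_Q(\Vb)$, and $\Hrm^i_c(\Yb_\Vb^{\Delta Q},k)\br_Q(e)=0$ for $i\neq d_Q(\Vb)$.
\end{prop}

\begin{proof}
Put $d=d_Q(\Vb)$ and $c=\dim(\Vb\cap F(\Vb))^Q$, so that $\dim F(\Vb)^Q=d+c$. We pass to an affine variety by inserting the opposite parabolic subgroup, an idea that we take from \cite{BR2}. The map $g\mapsto(g\Vb,g\Vb^-)$ identifies $\Xb=\LC^{-1}(\Vb^-\cdot F(\Vb))$ with $\Yb(\Vb,\Vb^-)$. By \eqref{eq:triple}, it identifies $\Xb_0=\LC^{-1}(F(\Vb))$ with the closed subvariety $\Yb_2$, which is a torsor over $\Yb_\Vb$ under $\Vb\cap F(\Vb)$.

Taking fixed points of a group of order prime to $p$ preserves smooth varieties and smooth maps between them. As $\Hrm^1(Q,\Vb\cap F(\Vb))$ is trivial, $\Xb_0^{\Delta Q}\to\Yb_\Vb^{\Delta Q}$ is an affine fibration of relative dimension $c$. The Lang map of $C_\Gb(Q)$ is \'etale, so $\Xb_0^{\Delta Q}$ and $\Xb^{\Delta Q}$ are \'etale over $F(\Vb)^Q$ and $(\Vb^-\cdot F(\Vb))^Q$. They have pure dimensions $d+c$ and $d+2c$. The first assertion follows.

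Corollary \ref{co:contraction} and Lemma \ref{le:smith}(a), applied to $\Xb\setminus\Xb_0$, give
$$\Hrm_c^i(\Yb_\Vb^{\Delta Q},k)\br_Q(e)\simeq\Hrm_c^{i+2c}(\Xb_0^{\Delta Q},k)\br_Q(e)\simeq\Hrm_c^{i+2c}(\Xb^{\Delta Q},k)\br_Q(e).$$
Since $\Xb^{\Delta Q}$ is smooth and affine, this is zero for $i<d$ by Artin's vanishing theorem.

By Theorem \ref{th:BR}(b) and Lemma \ref{le:smith}(b), the left-hand side is also isomorphic to $\Hrm^i(\Yb_\Vb^{\Delta Q},k)\br_Q(e)$. This is Poincar\'e dual to $\Hrm_c^{2d-i}(\Yb_\Vb^{\Delta Q},k)\br_Q(e^*)$, where $e^*$ is the image of $e$ under $l\mapsto l^{-1}$. That map exchanges $e_t^{\Lb^F}$ and $e_{t^{-1}}^{\Lb^F}$, so $e^*$ is regular. The vanishing for $i>d$ follows from the case already proved.
\end{proof}

\subsection{Choice of a chamber}
We use a chamber in good position, as in the work of He and Nie \cite{HN}.

\begin{prop}\label{pr:balanced}
There is $\Vb\in\VC$ such that $d_{nQn^{-1}}(\Vb)=d_Q(\Vb)$ for all $n\in N_{\Gb^F}(\Lb)$ and all $\ell$-subgroups $Q$ of $\Lb^F$.
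\end{prop}

\begin{proof}
On $\aG$, the map $F$ is a positive multiple of an automorphism $\phi$ of finite order $o$. Write $\aG=\bigoplus_j\aG_j$, where $\phi$ has eigenvalues $\exp(\pm\sqrt{-1}\,\vartheta_j)$ on $\aG_j$ and the $\vartheta_j\in[0,\pi]$ are distinct. For $H\in\HC$, let $j(H)$ be the least $j$ with $\aG_j\not\subset H$. This function is invariant under $F$ and $N_{\Gb^F}(\Lb)$. Choose $v_j\in\aG_j$ outside all hyperplanes not containing $\aG_j$, and let $\Vb$ be the chamber of $v=\sum_j\varepsilon^jv_j$ for small $\varepsilon>0$.

Let $H=\ker\alpha$ and $j=j(H)$. The hyperplane $\phi^{-i}H$ separates $\Vb$ from $F(\Vb)$ exactly when $\alpha(\phi^iv)$ and $\alpha(\phi^{i+1}v)$ have opposite signs. Now $\alpha(\phi^iv)$ has the sign of $\alpha(\phi^iv_j)$, which is non-zero and has the form $\rho\cos(i\vartheta_j+\omega)$. This changes sign $o\vartheta_j/\pi$ times as $i$ goes from $0$ to $o$. So the separating hyperplanes make up a proportion $\vartheta_j/\pi$ of the $F$-orbit of $H$. Since $m_Q$ is constant on that orbit,
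$$d_Q(\Vb)=\frac1\pi\sum_{H\in\HC}\vartheta_{j(H)}\,m_Q(H).$$
The proposition follows from \eqref{eq:invariance}.
\end{proof}

\section{Jordan decomposition}\label{se:jordan}

We return to the notation of \S\ref{se:intro} and prove Theorem \ref{th:main}. The idempotent $e=e_s^{\Lb^F}$ is regular. We have $\Lb^*=C_{\Gb^*}(Z(C^\circ_{\Gb^*}(s))^\circ)$, so $C_{\Gb^*}(s)$ normalizes $\Lb^*$. Duality identifies $A=N/\Lb^F$ with the stabilizer of the $\Lb^{*F^*}$-class of $s$ in $N_{\Gb^{*F^*}}(\Lb^*)/\Lb^{*F^*}$, which is the image of $C_{\Gb^*}(s)^{F^*}$. So $A$ is a subquotient of $C_{\Gb^*}(s)/C_{\Gb^*}^\circ(s)$, and the latter is an abelian $\ell'$-group \cite[Corollary 2.8]{Bon1}.

\subsection{Morita equivalence}
As in \cite[\S7.C]{BDR}, we descend from $\Gbt$.

\begin{proof}[Proof of Theorem \ref{th:main}(a)]
The maps $\Theta$ give the independence of $\Pb$. Fix $\Vb$ and apply Theorem \ref{th:action} to $\Gbt$, $\Lbt$, $e$ and $\tilde N=N\Lbt^F$. It makes $\tilde M=\Hrm_c^*(\Yb_\Vb^{\Gbt},\OC)e$ an $(\OC\Gbt^F,\OC\tilde Ne)$-bimodule.

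The group $A$ permutes the classes of semisimple $\ell'$-elements $\tilde t\in\Lbt^{*F^*}$ above the class of $s$. It does so freely, since $C_{\Gbt^*}(\tilde t)\subset\Lbt^*$. Each class has a representative above $s$ itself. If two such representatives are conjugate under $g\in\Gbt^{*F^*}$, the image of $g$ in $\Gb^*$ centralizes $s$ and so defines an element of $A$. Thus the $A$-orbits correspond bijectively to the classes of semisimple $\ell'$-elements of $\Gbt^{*F^*}$ above the class of $s$.

Let $f$ be the sum of the $e_{\tilde t}^{\Lbt^F}$ over representatives of these orbits. By \eqref{eq:tilde} and Theorem \ref{th:BR}(c), $\tilde Mf$ induces a Morita equivalence between $\OC\Gbt^Fe_s^{\Gb^F}$ and $\OC\Lbt^Ff$. The $A$-conjugates of $f$ are orthogonal and add up to $e$. So $f\OC\tilde Nf=\OC\Lbt^Ff$, and multiplication by $f$ is a Morita equivalence between $\OC\tilde Ne$ and that algebra. Hence $\tilde M$ induces a Morita equivalence between $\OC\Gbt^Fe_s^{\Gb^F}$ and $\OC\tilde Ne$.

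These algebras are graded by the group $\Gbt^F/\Gb^F=\tilde N/N$. On each variety $\Yb(\Vb_\bullet)$ for $\Gbt$, the class of $g_1$ modulo $\Gb$ is a locally constant function with values in that group, and shifts and contractions preserve it. So \eqref{eq:action} shows that $\tilde M$ is a graded bimodule. Its identity component $M$ is an extension of $M(\Vb)$ to $N$, and $\tilde M=\OC\Gbt^F\otimes_{\OC\Gb^F}M=M\otimes_{\OC N}\OC\tilde N$. Being a summand of $\tilde M$, the bimodule $M$ is projective on each side. Taking identity components in the two isomorphisms given by $\tilde M$, we obtain
$$\OC Ne\xrightarrow{\ \sim\ }\End_{\OC\Gb^F}(M)^\opp,\qquad\OC\Gb^Fe_s^{\Gb^F}\xrightarrow{\ \sim\ }\End_{(\OC N)^\opp}(M).$$
So $M$ induces a Morita equivalence.
\end{proof}

\subsection{Rickard equivalence and local structure}
We call a complex of $\ell$-permutation modules \emph{locally concentrated} if each of its Brauer quotients has cohomology in at most one degree.

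\begin{proof}[Proof of Theorem \ref{th:main}(b), (c) and (d)]
Put $C_0=\GG_c(\Yb_\Vb,\OC)^\red e$ and $C_1=\Ind_{\Gb^F\times\Lb^F}^{\Gb^F\times N}C_0$. By Lemma \ref{le:diagonal}, $C_0$ is splendid, and $\Br_R(C_1)=0$ unless $R$ is conjugate to some $\Delta Q$ with $Q\subset\Lb^F$. As complexes of vector spaces,
\begin{equation}\label{eq:mackey}
\Br_{\Delta Q}(C_1)\simeq\bigoplus_{n\in N/\Lb^F}\Br_{\Delta(nQn^{-1})}(C_0).
\end{equation}
All summands vanish if $\br_Q(e)=0$. By \eqref{eq:rickard} and Proposition \ref{pr:local}, the summand indexed by $n$ has no cohomology outside degree $d_{nQn^{-1}}(\Vb)$.

(b) Balanced parabolic subgroups exist by Propositions \ref{pr:local} and \ref{pr:balanced}. If $\Pb$ is balanced, \eqref{eq:mackey} shows that $C_1$ is locally concentrated. Lemma \ref{le:extension} gives a direct summand $C$ of $C_1$ that extends $C_0$ and has cohomology $M$. It is splendid, and it induces a Rickard equivalence by (a) and Proposition \ref{pr:rickard}.

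(c) Take $\Pb$ balanced. If the blocks $b$ and $b'$ correspond under $M$, then $bCb'$ induces a splendid Rickard equivalence between them. We use a general theorem of Puig \cite{Pu}, in the form of \cite[Theorems 1.1 and 1.6]{BP}: for a splendid Rickard complex between two blocks, there is an isomorphism $\varphi$ between defect groups which identifies the fusion systems of suitable maximal subpairs, and whose graph gives a non-zero Brauer quotient of the complex. Here that graph is conjugate to a subgroup of $\Delta\Lb^F$. After conjugation, $\varphi$ is the identity.

(d) Suppose that $C_0$ extends to $N$ up to homotopy. Then the summands in \eqref{eq:mackey} are homotopy equivalent to each other, so $C_1$ is locally concentrated. As in (b), $C_0$ extends to a complex $C$ inducing a Rickard equivalence. Let $\br_Q(e)\ne0$. Then
$$\Br_{\Delta Q}(C^*\otimes_{\OC\Gb^F}C)\simeq kC_N(Q)\br_Q(e)\neq0,$$
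so $\Br_{\Delta Q}(C)$ is not acyclic, by \eqref{eq:tensor} and the two observations that follow it. Its cohomology lies in degree $d_Q(\Vb)$. For $n\in N$, the element $(n,n)$ maps it isomorphically to $\Br_{\Delta(nQn^{-1})}(C)$. Hence $d_Q(\Vb)=d_{nQn^{-1}}(\Vb)$, and $\Pb$ is balanced.
\end{proof}

\begin{contre}\label{ex:sl8}
Let $\Gb=\mathbf{SL}_8$, split over $\FM_q$ with $q=13$, and let $\ell=5$. Note that $q^2+1=2\cdot5\cdot17$. Embed $\FM_{q^4}^\times\times\FM_{q^4}^\times$ block-diagonally in $\mathrm{GL}_8(q)$. Let $s\in\mathrm{PGL}_8(q)$ be the image of $(t,-t)$, where $t$ has order $17$. The eight eigenvalues are distinct, so $\Lb$ is a maximal torus, and $\Lb^F$ consists of the pairs $(x,y)$ such that $xy$ has norm $1$. The exchange of the two blocks sends $(t,-t)$ to its negative, so it fixes $s$ and defines an element $n\in N$.

Let $x\in\FM_{q^4}^\times$ have order $5$, and let $Q$ be generated by $(x,1)\in\Lb^F$. We have $\br_Q(e)\neq0$, because $\Lb^F$ is abelian. The roots trivial on $Q$ are those of the second block, and the roots trivial on $nQn^{-1}$ are those of the first. A Borel subgroup containing $\Lb$ is an ordering of the eight eigenlines, which $F$ permutes in two cycles of length $4$. Choose the ordering so that $F$ acts on the first block as $2341$ and on the second as $3421$, in one-line notation. These $4$-cycles have $3$ and $5$ inversions. So $d_Q(\Vb)=5$ and $d_{nQn^{-1}}(\Vb)=3$. This Borel subgroup is not balanced, and $\GG_c(\Yb_\Vb,\OC)e$ does not extend to $N$.
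\end{contre}

\begin{rema}
The step of \cite{BDR} affected by this example is the proof of Theorem A.4 there. It discards the Brauer quotients of $C_0^*\otimes_{\OC\Gb^F}C_0$ at the subgroups of $\Lb^F\times\Lb^F$ that are not conjugate into the diagonal. These quotients need not vanish at the graph of conjugation by an element of $N$.
\end{rema}

\appendix

\section{Locally concentrated complexes}

Here $G$ is a finite group. Locally concentrated complexes are, up to shift, the endosplit $\ell$-permutation resolutions of Rickard \cite[\S7]{Ri2}; see Miller \cite{Mi} for this description. The arguments below go back to Rickard and to Bouc \cite{Bou}, and we give them in full.

\begin{lem}\label{le:endosplit}
Let $X$ be a locally concentrated complex of $\ell$-permutation $\OC G$-modules. The canonical map $\End_{\Ho(\OC G)}(X)\to\End_{\OC G}(\Hrm^*X)$ is bijective. In particular, if $X$ is acyclic, it is contractible.
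\end{lem}

\begin{proof}
Since $k\otimes X$ has cohomology in at most one degree, $\Hrm^*X$ is free and lies in that degree. Let $D=X^*\otimes_\OC X$. Each $\Br_R(D)=\Br_R(X)^*\otimes_k\Br_R(X)$ has cohomology in degree $0$ only. Suppose that the last non-zero term $D^i$ has $i>0$. The differential $D^{i-1}\to D^i$ is onto on all Brauer quotients. By induction on $|R|$ and Nakayama's lemma, it is onto on $R$-fixed points for every $\ell$-subgroup $R$. So every map $\OC[G/R]\to D^i$ lifts to $D^{i-1}$, and the differential splits. We may therefore remove a contractible summand and shorten $D$. Repeating this, and doing the same for the dual, we see that $D$ is homotopy equivalent to $\Hrm^0D=\End_\OC(\Hrm^*X)$. Now take fixed points under $G$.
\end{proof}

\begin{lem}\label{le:extension}
Let $G_0$ be a normal subgroup of $G$ of index prime to $\ell$. Let $X_0=X_0^\red$ be a complex of $\ell$-permutation $\OC G_0$-modules such that $X_1=\Ind_{G_0}^GX_0$ is locally concentrated. If $M$ is an extension of $\Hrm^*X_0$ to $G$, then $X_1$ has a direct summand $X$ with $\Hrm^*X\simeq M$ and $\Res^G_{G_0}X\simeq X_0$.
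\end{lem}

\begin{proof}
The module $M$ is a summand of $\Ind\Res M=\Hrm^*X_1$. By Lemma \ref{le:endosplit} and lifting of idempotents, it is the cohomology of a summand $X$ of $X_1$. Both $\Res X$ and $X_0$ are summands of $\Res X_1$, so their direct sum is locally concentrated. By Lemma \ref{le:endosplit}, the isomorphism between their cohomology modules lifts to a homotopy equivalence. Neither has a non-zero contractible summand, since $\Res X_1$ is a sum of conjugates of $X_0$. So they are isomorphic.
\end{proof}

\begin{prop}\label{pr:rickard}
Let $H$ be a subgroup of $G$, and let $b$ and $c$ be central idempotents of $\OC G$ and $\OC H$. Let $X=X^\red$ be a splendid, locally concentrated complex of $(\OC G,\OC H)$-bimodules. If $\Hrm^*X$ induces a Morita equivalence between $\OC Gb$ and $\OC Hc$, then $X$ induces a Rickard equivalence between them.
\end{prop}

\begin{proof}
By Lemma \ref{le:endosplit}, $X$ has no non-zero acyclic summand, so $X=bXc$. Its terms are projective on each side. Put $D=X^*\otimes_{\OC G}X$.

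We first show that $D$ is locally concentrated. Let $R$ be an $\ell$-subgroup of $H\times H$, with projections $p_1$ and $p_2$. For a homomorphism $\varphi:R\to G$, let $R_i^\varphi\subset G\times H$ be the image of $(\varphi,p_i)$. The product of fixed vectors defines a natural map
\begin{equation}\label{eq:tensor}
\bigoplus_\varphi\Br_{R_1^\varphi}(X)^*\otimes_{kC_G(\varphi(R))}\Br_{R_2^\varphi}(X)\longrightarrow\Br_R(D),
\end{equation}
where $\varphi$ is taken up to $G$-conjugacy. It is an isomorphism. Indeed, it is enough to check this for two permutation modules on $G$-free sets $\Omega_1$ and $\Omega_2$. There it expresses the fact that $R$ fixes the $G$-orbit of a point of $\Omega_1\times\Omega_2$ if and only if the graph of some $\varphi$, necessarily unique, fixes the point.

We make two observations on \eqref{eq:tensor}. Since $X$ is splendid, only the class of $\varphi=p_1$ contributes. In that term, each factor is a bounded complex of projective $kC_G(\varphi(R))$-modules with cohomology in at most one degree, so it is homotopy equivalent over that group to its cohomology. Hence $D$ is locally concentrated.

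By hypothesis, the canonical map $\OC Hc\to D$ is a quasi-isomorphism. The complex $D$ is self-dual, so dualizing gives a quasi-isomorphism $D\to(\OC Hc)^*$. The composite is an isomorphism of bimodules. So $D=\OC Hc\oplus D'$ with $D'$ acyclic, and $D'$ is contractible by Lemma \ref{le:endosplit}.

The same duality argument gives $X\otimes_{\OC H}X^*=\OC Gb\oplus D''$. Tensoring with $X$, we see that $X\oplus(D''\otimes_{\OC G}X)$ is homotopy equivalent to $X$. By the Krull--Schmidt theorem, $D''\otimes_{\OC G}X$ is contractible. Then so is $D''$, which is a summand of $D''\otimes_{\OC G}X\otimes_{\OC H}X^*$.
\end{proof}

\end{document}
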